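\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dep}{depth}

\begin{document}

\title{Bounded-degree graphs excluding a fat minor\\ have asymptotic dimension at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every finite graph $J$ and all $K,\Delta\in\N$, the graphs of maximum degree at most $\Delta$ with no $K$-fat $J$ minor have asymptotic dimension at most $2$. The bound is best possible. It is the bound predicted by the fat minor conjecture of Georgakopoulos and Papasoglu, and it holds for every $J$ although that conjecture is false. As a consequence, a complete Riemannian manifold whose Ricci curvature is bounded below and whose asymptotic dimension is at least $3$ contains every finite graph as an asymptotic minor.
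\end{abstract}

\noindent{\bf Keywords:} coarse graph theory, fat minor, asymptotic dimension, clustered colouring.

\noindent{\bf MSC 2020 Classification:} 05C83, 51F30, 54F45, 05C15, 05C63.

\section{Introduction}

Coarse graph theory asks which parts of structural graph theory remain visible when graphs are considered up to quasi-isometry. Its substitute for a minor is a \emph{$K$-fat minor}: a model in which any two pieces that are not required to touch lie at distance at least $K$ (see Section~\ref{sec:fat}). A graph that is a $K$-fat minor of $G$ for all $K$ is an \emph{asymptotic minor} of $G$. The subject has largely been organised around the following conjecture.

\begin{conjecture}[Georgakopoulos and Papasoglu \cite{GP}]\label{conj}
Let $J$ be a finite graph and $K\in\N$. The graphs without a $K$-fat $J$ minor are uniformly quasi-isometric to graphs without a $J$ minor.
\end{conjecture}

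This holds for some small graphs, among them $K_4$ \cite{AJKW}, and Albrechtsen, Distel and Georgakopoulos \cite{ADG} proved it for $K_{2,t}$. In general it fails \cite{DHIM}, already for $K_6$ \cite{ADG2}, and it fails even if the excluded minor in the conclusion may be much larger than $J$ \cite{AD}. One is therefore left to ask which of its consequences are true. Coarse forms of the separator theorem \cite{BLPP} and of uniform quasi-wideness \cite{FLMPP} have recently been proved.

For geometry, the main consequence concerns Gromov's asymptotic dimension \cite{Gr}. Ostrovskii and Rosenthal \cite{OR} bounded the dimension of $K_t$-minor-free graphs by $4^t$, and Fujiwara and Papasoglu \cite{FP} asked whether the bound can be made independent of $t$. Bonamy et al.\ \cite{BBEGLPS} used the Graph Minor Structure Theorem to show that the right bound is $2$, and began the study of classes with an excluded asymptotic minor. As asymptotic dimension is a quasi-isometry invariant, Conjecture~\ref{conj} would have given the bound $2$ for these classes too. The closest earlier work is by Hickingbotham, Illingworth, Micek and Walczak \cite{HIMW}. They record as a major open problem whether the dimension of these classes is even finite. They prove that it is when the excluded fat minor is planar, and also when a string graph is excluded as an induced minor.

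We obtain the sharp bound, for every excluded graph, when the degrees are bounded.

\begin{theorem}\label{thm:main}
For every finite graph $J$ and all $K,\Delta\in\N$, the class of graphs of maximum degree at most $\Delta$ with no $K$-fat $J$ minor has asymptotic dimension at most $2$.
\end{theorem}

The hexagonal lattice shows that $2$ cannot be improved if $J$ is non-planar and $\Delta\ge3$. The theorem transfers to all geodesic spaces of bounded geometry.

\begin{corollary}\label{cor:geo}
Let $M$ be a geodesic metric space that is quasi-isometric to a graph of bounded degree, for example a complete Riemannian manifold with Ricci curvature bounded below. If $M$ has asymptotic dimension at least $3$, then every finite graph is an asymptotic minor of $M$.
\end{corollary}

It also extends the theorem of Liu and Oum \cite{LO} on clustered colourings from minors to fat minors. Our proof does not use the Graph Minor Structure Theorem.

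\begin{corollary}\label{cor:col}
For all $J,K,\Delta$ there is $a\in\N$ such that every graph of maximum degree at most $\Delta$ with no $K$-fat $J$ minor has a $3$-colouring in which every monochromatic component has at most $a$ vertices.
\end{corollary}

\subsection{Other problems}

We have not been able to remove the bound on the degree, which the results of \cite{HIMW} do not need. Nor is our control function linear, so we obtain no bound on the Assouad--Nagata dimension.

\begin{question}\label{q}
Does the class of all graphs with no $K$-fat $J$ minor have asymptotic dimension at most $2$? Does it have Assouad--Nagata dimension at most $2$?
\end{question}

Section~\ref{sec:end} explains what is missing. Our method produces no quasi-isometry, so it does not address the question of \cite{ADG} whether Conjecture~\ref{conj} holds for $K_{3,t}$.

\subsection{Proof approach}

We start from the cop decomposition of minor-free graphs, which goes back to Andreae \cite{An} and was developed for metric problems in \cite{AGGNT,CCLMST}. There one repeatedly deletes a few geodesics from a component of what is left of the graph. The deleted sets that a component still sees form a clique minor, so there are few of them.

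Two things go wrong for fat minors. First, a new set must reach each old one along a route that keeps clear of the others. We give older sets much larger radii, and when an old set cannot be reached cleanly we replace it by the union of the younger ones. Second, fatness forces us to delete balls of $G$ around our paths, whereas each path is a geodesic only in the part of $G$ that was left when it was chosen. So the deleted region need not resemble a line. We show that where it does not, it lies next to a stack of many far-apart connected sets. Such a region has bounded tree-width, since otherwise we can use the sets of the stack, one for each branch set, to build a fat $K_{t,t}$ minor.

Thus $G$ is cut into one-dimensional pieces along one-dimensional boundaries, in a hierarchy with at most $t$ levels. A gluing lemma shows that passing to the next level preserves the bound $2$. Section~\ref{sec:overview} gives the precise statements.

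\section{Preliminaries}

Graphs are simple and may be infinite. We identify a path with its vertex set when convenient. A set $C\subseteq V(G)$ is \emph{connected} if it is non-empty and $G[C]$ is connected. We write $N(C)$ for the set of vertices outside $C$ with a neighbour in $C$, and $\partial C$ for the set of vertices of $C$ with a neighbour outside $C$.

\subsection{Distances}

We write $d$ for the distance in $G$, and $B(U,r)$ for the set of vertices at distance at most $r$ from $U$. The distance to the empty set is $\infty$. For a connected set $C$, the symbols $d_C$ and $B_C$ have the same meaning in $G[C]$. A \emph{geodesic of $C$} is a shortest path of $G[C]$ between two vertices.

The \emph{$r$-near-components} of a set $X\subseteq C$ \emph{in $C$} are the components of the graph on $X$ in which $x,y$ are adjacent when $d_C(x,y)\le r$. If $G$ has maximum degree at most $\Delta$, where $\Delta\ge2$, then a ball of radius $r$ has at most $\Delta^{r+1}$ vertices.

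\subsection{Fat minors}\label{sec:fat}

Let $K\ge1$. A \emph{$K$-fat model} of $J$ in $G$ consists of a connected \emph{branch set} $U_x$ for each $x\in V(J)$ and a \emph{branch path} $E_{xy}$ for each $xy\in E(J)$. The path $E_{xy}$ runs from $U_x$ to $U_y$ and has no inner vertex in these sets. Any two of these objects must be at distance at least $K$, unless they are $U_x$ and $E_{xy}$ for some edge $xy$. If such a model exists, then $J$ is a \emph{$K$-fat minor} of $G$. The $0$-fat minors are the ordinary minors.

A $K$-fat model of $K_t$ contains one of every graph with at most $t$ vertices. A $K$-fat model of $K_{t,t}$ yields one of $K_t$: merge the branch sets along the branch paths of a perfect matching.

\subsection{Dimension and tree-width}

A class of graphs has \emph{asymptotic dimension at most $n$} if for every $r$ there is $D$ such that each graph in the class has a colouring with $n+1$ colours in which all $r$-near-components of all colour classes have diameter at most $D$.

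We need a relative version. Fix $\Delta\ge2$. A \emph{pair} $(X,C)$ consists of a connected set $C$ in a graph of maximum degree at most $\Delta$ and a set $X\subseteq C$. An \emph{$(r,a)$-colouring} of $X$ in $C$ is a colouring of $X$ in which each $r$-near-component in $C$ of each colour class has at most $a$ vertices. A family of pairs has \emph{dimension at most $n$} if for every $r$ there is $a$ such that every pair in the family has an $(r,a)$-colouring with $n+1$ colours.

The next two lemmas are standard (compare \cite{BD}); we prove them in the form we need.

\begin{lemma}\label{lem:basic}
Let $(X,C)$ and $(X',C)$ be pairs. All colourings below are in $C$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $X'$ has an $(r,a)$-colouring and $X$ has an $((a+1)r,a')$-colouring with the same colours, then $X\cup X'$ has an $(r,a'\Delta^{ar+1})$-colouring with these colours.
\item If $X$ has an $(r+2w,a)$-colouring, then $B_C(X,w)$ has an $(r,a\Delta^{w+1})$-colouring with the same colours.
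\item If $P$ is a geodesic of a connected set $D\supseteq C$, then $C\cap B_D(P,w)$ has an $(r,(r+2w)\Delta^{w+1})$-colouring with two colours.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the colouring of $X$ on $X$ and that of $X'$ on $X'\setminus X$. Let $Y$ be a monochromatic $r$-near-component. If $Y$ avoids $X$, then $|Y|\le a$. Otherwise $Y\subseteq B_C(Y\cap X,ar)$, and $Y\cap X$ lies in one monochromatic $(a+1)r$-near-component of $X$.

(ii) Give each vertex the colour of a nearest vertex of $X$.

(iii) Let $p$ be an end of $P$, and colour $x$ by the parity of $\lfloor d_D(p,x)/r\rfloor$. This integer is constant on each monochromatic $r$-near-component. So each such component lies within distance $w$ of at most $r+2w$ vertices of $P$.
\end{proof}

Hence having dimension at most $n$ is preserved by taking subsets, neighbourhoods of bounded radius in $C$, and unions of boundedly many sets.

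\begin{lemma}\label{lem:mult}
A family of pairs has dimension at most $n$ if and only if for every $r$ there is $a$ with the following property: for each pair $(X,C)$ in the family, $X$ has a partition into parts of size at most $a$ such that every ball of radius $r$ in $G[C]$ meets at most $n+1$ parts.
\end{lemma}

\begin{proof}
The monochromatic $2r$-near-components of a $(2r,a)$-colouring form such a partition. Conversely, take a partition for the radius $(n+1)r$, and let $\cP_j(x)$ be the set of parts meeting $B_C(x,jr)$. Colour $x\in X$ by some $j\in\{0,\dots,n\}$ with $\cP_j(x)=\cP_{j+1}(x)$. If $x,y$ both have colour $j$ and $d_C(x,y)\le r$, then $\cP_j(x)\subseteq\cP_{j+1}(y)=\cP_j(y)$, and vice versa. So each monochromatic $r$-near-component lies within distance $nr$ of a single part.
\end{proof}

We use two results on tree-width. The first combines the tree-width theorem and the compactness theorem of \cite{BBEGLPS}.

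\begin{theorem}[Bonamy et al.\ \cite{BBEGLPS}]\label{thm:tw}
For every $w$, the class of graphs all of whose finite subgraphs have tree-width at most $w$ has asymptotic dimension at most $1$.
\end{theorem}

\begin{theorem}[Seymour and Thomas \cite{ST}]\label{thm:haven}
Every finite graph $H$ of tree-width at least $\theta-1$ has a \emph{haven of order $\theta$}: a map $\beta$ assigning to each set $Z$ of fewer than $\theta$ vertices the vertex set of a component of $H-Z$, such that $\beta(Z')\subseteq\beta(Z)$ whenever $Z\subseteq Z'$.
\end{theorem}

\section{Structure of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

From now on we fix integers $t\ge2$, $K\ge1$ and $\Delta\ge2$. Let $\cG$ be the class of connected graphs of maximum degree at most $\Delta$ with no $K$-fat $K_t$ minor. It suffices to prove that $\cG$ has asymptotic dimension at most $2$. Put
\[
\rho_i:=40^{\,t+1-i}K\qquad(1\le i\le t).
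\]

The first step is the decomposition. In a rooted tree, every node counts as one of its own ancestors.

\begin{lemma}\label{lem:dec}
There is $p=p(t)$ such that for every $G\in\cG$ there is a rooted tree $\cS$, whose nodes we call \emph{states}, with the following properties.
\begin{enumerate}[label=\rm(D\arabic*)]
\item\label{D1} Each state $\sigma$ has a \emph{list} $(S_1,\dots,S_k)$ of vertex sets, of \emph{length} $k\le t-1$, and a \emph{domain} $C_\sigma$, which is the vertex set of a component of $G-\bigcup_{m\le k}B(S_m,\rho_m)$. The list of the root is empty. Each vertex lies in only finitely many domains.
\item\label{D2} Each such $\sigma$ has an \emph{index} $i$ with $1\le i\le\min\{k+1,t-1\}$ and a \emph{new set} $S$. The children of $\sigma$ have the list $(S_1,\dots,S_{i-1},S)$, and their domains are the components of $G[C_\sigma\setminus B(S,\rho_i)]$. If $i\le k$, then none of these domains has a neighbour in $B(S_i,\rho_i)$.
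\item\label{D3} Each of $S_1,\dots,S_k,S$ is a union of at most $p$ paths, each of which is a geodesic of the domain of an ancestor of $\sigma$.
\end{enumerate}
\end{lemma}

By \ref{D2}, the domains of incomparable states are disjoint and non-adjacent. We fix such a tree for each $G\in\cG$. Families of pairs indexed by states always range over all $G\in\cG$ at once.

The second step shows that the boundaries of the domains are one-dimensional.

\begin{lemma}\label{lem:bdry}
The family of all pairs $(\partial C_\sigma,C_\sigma)$ has dimension at most $1$.
\end{lemma}

The last step is the gluing. A \emph{nested system} in a graph of maximum degree at most $\Delta$ consists of a tree $T$ with root $o$ and of pairs $(W_s,C_s)$, $s\in V(T)$, such that
\begin{enumerate}[label=\rm(N\arabic*)]
\item\label{N1} the sets $C_{s'}$ of the children $s'$ of a node $s$ are disjoint subsets of $C_s\setminus W_s$, and each vertex lies in only finitely many sets $C_s$; and
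\item\label{N2} $N(C_{s'})\cap C_o\subseteq W_s$ whenever $s'$ is a child of $s$.
\end{enumerate}

\begin{lemma}\label{lem:glue}
Consider a family of nested systems. Suppose that the family of all their pairs $(W_s,C_s)$ has dimension at most $2$, and that the family of all their pairs $(\partial C_s,C_s)$ has dimension at most $1$. Then the family of their pairs $(\bigcup_sW_s,C_o)$ has dimension at most $2$.
\end{lemma}

These three lemmas imply the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a state $\sigma$ with index $i$ and new set $S$, let $R(\sigma):=C_\sigma\cap B(S,\rho_i)$. Take $x\in R(\sigma)$ and a path of length at most $\rho_1$ from $x$ to $S$. If this path leaves $C_\sigma$, then $x\in B_{C_\sigma}(\partial C_\sigma,\rho_1)$. Otherwise $x\in B_D(P,\rho_1)$ for one of the at most $p$ paths $P$ given by \ref{D3}, which is a geodesic of a domain $D\supseteq C_\sigma$. By Lemmas~\ref{lem:basic} and~\ref{lem:bdry}, the pairs $(R(\sigma),C_\sigma)$ have dimension at most $1$.

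For a state $\sigma$ of length $k$, let $W(\sigma)$ be the set of vertices of $C_\sigma$ that lie in the domain of no proper descendant of $\sigma$ of length at most $k$. We show by downward induction on $k$ that the pairs $(W(\sigma),C_\sigma)$, for $\sigma$ of length $k$, have dimension at most $2$. For $k=0$ we have $W(\sigma)=C_\sigma=V(G)$, so this proves the theorem.

If the index of $\sigma$ is at most $k$, then $W(\sigma)=R(\sigma)$. This is always so for $k=t-1$. Suppose then that the index is $k+1$. Let $T$ consist of $\sigma$ and of its descendants $\tau$ of length $k+1$ for which all states strictly between $\sigma$ and $\tau$ have length at least $k+1$. The order of $\cS$ makes $T$ a tree with root $\sigma$. Put $W_\sigma:=R(\sigma)$, and $W_\tau:=W(\tau)$ for the other nodes $\tau$ of $T$. Then \ref{N1} holds. Moreover, every $v\in W(\sigma)$ lies in $W_\tau$, where $\tau$ is the last node of $T$ whose domain contains $v$.

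To check \ref{N2}, let $\tau'$ be a child of $\tau$ in $T$, and let $y\in N(C_{\tau'})\cap C_\sigma$. If $\tau=\sigma$, then $\tau'$ is a child of $\sigma$ in $\cS$, and so $y\in R(\sigma)$. Otherwise let $(S_1,\dots,S_{k+1})$ be the list of $\tau$; it extends the list of $\sigma$. All states strictly between $\tau$ and $\tau'$ have length greater than $k+1$. So the parent of $\tau'$ in $\cS$ has index $k+1$, and its list begins with $S_1,\dots,S_{k+1}$. By \ref{D2} we have $y\notin B(S_{k+1},\rho_{k+1})$. As $y\in C_\sigma$, it also avoids $B(S_m,\rho_m)$ for $m\le k$. Since $y$ has a neighbour in $C_\tau$, it follows from \ref{D1} that $y\in C_\tau$. A proper descendant of $\tau$ of length at most $k+1$ whose domain contains $y$ would be incomparable with $\tau'$, which is impossible as $y\in N(C_{\tau'})$. Hence $y\in W(\tau)$.

So we have a family of nested systems. By Lemma~\ref{lem:bdry} and the induction hypothesis, Lemma~\ref{lem:glue} applies to it and completes the induction.
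\end{proof}

\section{Proof of Lemma~\ref{lem:dec}}

We first describe the configuration that forces a fat clique.

\begin{lemma}\label{lem:clique}
Let $S_1,\dots,S_t$ be connected sets in a graph $G$. Suppose that for all $i<j$ we have $d(S_i,S_j)>\rho_i$, and that there is a vertex $x_{ij}\in S_j$ with
\begin{equation}\label{eq:contact}
d(x_{ij},S_i)=\rho_i+1\qquad\text{and}\qquad d(x_{ij},S_m)>\rho_i/2\ \text{ whenever } i<m<j.
\end{equation}
Then $K_t$ is a $K$-fat minor of $G$.
\end{lemma}

\begin{proof}
Let $R_{ij}$ be a shortest path from $x_{ij}$ to $S_i$, and let $T_{ij}$ be its initial subpath of length $\rho_i/8+K\le0.15\rho_i$. If $d(v,S_i)>\rho_i$, then the vertex reached after $s$ steps along $R_{ij}$ has distance at least $\max\{s,\,d(v,x_{ij})-s\}$ from $v$. In particular,
\begin{equation}\label{eq:half}
d(v,R_{ij})\ge d(v,x_{ij})/2\qquad\text{whenever } d(v,S_i)>\rho_i.
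\end{equation}
Put $U_i:=B(S_i,\,7\rho_i/8+1-K)$, so that $T_{ij}$ ends at its first vertex in $U_i$. We check three estimates, using $\rho_{i+1}=\rho_i/40$ and $\rho_t=40K$.

\smallskip
(a) \emph{$d(U_i,U_j)\ge K$ for $i<j$.} Indeed, this distance is at least $\rho_i/8-\rho_j$.

\smallskip
(b) \emph{$d(T_{ij},U_m)\ge K$ for $m\notin\{i,j\}$.} If $m<i$, the distance is at least $\rho_m/8-0.15\rho_i$. If $i<m<j$, it is at least $\rho_i/2-0.15\rho_i-\rho_m$ by \eqref{eq:contact}. If $m>j$, it is at least $\rho_j/2-\rho_m$, by \eqref{eq:half} applied to the vertices of $S_m$.

\smallskip
(c) \emph{$d(T_{ij},T_{hl})\ge K$ for $(i,j)\ne(h,l)$.} If $h=i$ and, say, $j<l$, then $d(x_{il},x_{ij})>\rho_i/2$ by \eqref{eq:contact}, so the distance is at least $0.2\rho_i$. Otherwise we may assume $h>i$. Then $d(x_{hl},x_{ij})>\rho_h$: for $h<j$ this distance exceeds $\rho_i/2-\rho_h-1$ by \eqref{eq:contact}, and for $h\ge j$ it is at least $d(S_l,S_j)>\rho_j$. Now \eqref{eq:half} gives $d(T_{ij},T_{hl})\ge\rho_h/2-0.15\rho_h$.

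\smallskip
Let $E_{ij}$ consist of the last $K$ edges of $T_{ij}$, and let $H_{ij}$ be the path formed by the other edges of $T_{ij}$. Then $d(H_{ij},U_i)\ge K$. Also $E_{ij}$ avoids $U_j$, because $d(E_{ij},S_j)\ge\rho_i/8$. Together with (a)--(c), this shows that the sets $U_j\cup\bigcup_{i<j}H_{ij}$ and the paths $E_{ij}$ form a $K$-fat model of $K_t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Enumerate $V(G)$. We build $\cS$ from the root downwards. For a state with list $(S_1,\dots,S_k)$ and domain $C$, and for $0\le i\le k$, let $D_i$ be the component of $G-\bigcup_{m\le i}B(S_m,\rho_m)$ that contains $C$. We maintain the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item $C=D_k$, and each $D_i$ is the domain of an ancestor with list $(S_1,\dots,S_i)$.
\item Each $S_j$ is a connected subset of $D_{j-1}$. In particular, $d(S_i,S_j)>\rho_i$ for $i<j$.
\item For all $i<j\le k$ there is $x_{ij}\in S_j$ satisfying \eqref{eq:contact}.
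\end{enumerate}
Call $i\in\{1,\dots,k\}$ \emph{exposed} if some $x\in C$ satisfies $d(x,S_i)=\rho_i+1$ and $d(x,S_m)>\rho_i/2$ for all $m$ with $i<m\le k$. If $k\ge1$, then $k$ is exposed. Indeed, $D_{k-1}$ is connected and contains the disjoint sets $C$ and $S_k$. So $C$ has a neighbour in $D_{k-1}\setminus C$, and this neighbour must lie in $B(S_k,\rho_k)$.

\smallskip
\emph{Case 1: every $i\le k$ is exposed.} Choose a witness $x_{i,k+1}\in C$ for each $i$. Let $S$ consist of the first vertex of $C$ in our enumeration, together with a geodesic of $C$ from this vertex to each witness. The sequence $S_1,\dots,S_k,S$ satisfies (2) and (3), so $k+1\le t-1$ by Lemma~\ref{lem:clique}. We give the state the index $k+1$ and the new set $S$, and define its children as in \ref{D2}. They satisfy (1)--(3).

\smallskip
\emph{Case 2: some $i<k$ is not exposed.} The sets $S_{i+1},\dots,S_k$ all lie in $D_i$. Let $S$ be their union, together with a geodesic of $D_i$ from $S_{i+1}$ to $S_m$ for each $m>i+1$. We give the state the index $i$ and the new set $S$, and define its children as in \ref{D2}. They satisfy (2), as $S\subseteq D_i\subseteq D_{i-1}$. They satisfy (3), because for $h<i$ the vertex $x_{h,i+1}$ can serve as $x_{hi}$.

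Let $C'$ be the domain of a child. It has no neighbour in $B(S_i,\rho_i)$. Otherwise some $x\in C'$ would satisfy $d(x,S_i)=\rho_i+1$. As $i$ is not exposed, $x$ would then lie within distance $\rho_i/2$ of $S$, contrary to the choice of $C'$. Moreover, $B(S_m,\rho_m)\subseteq B(S,\rho_i)$ for all $m>i$. Hence $N(C')\subseteq B(S,\rho_i)\cup\bigcup_{m<i}B(S_m,\rho_m)$, which gives (1).

\smallskip
This defines $\cS$, and \ref{D2} holds. Case~1 removes the first vertex of the domain, and Case~2 shortens the list. So every vertex lies in finitely many domains, and \ref{D1} holds. Finally, a set in position $i$ of a list is a union of at most $p_i$ paths as in \ref{D3}, where $p_i:=t+\sum_{m=i+1}^{t-1}(p_m+1)$. Thus \ref{D3} holds with $p:=p_1$.
\end{proof}

\section{Stacks and $K$-fat $K_{t,t}$ minors}

In this section we study regions that lie close to many far-apart connected sets. In the first lemma, every vertex $y$ of the region has a short `column' $\Gamma_y$ that passes these sets in a fixed order.

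\begin{lemma}\label{lem:stack}
For every $R$ there is $\theta=\theta(t,K,\Delta,R)$ with the following property. Let $G\in\cG$, let $L_1,\dots,L_t$ be connected sets pairwise at distance at least $5K$, and let $Y\subseteq V(G)$ be finite. Suppose that for each $y\in Y$ there are connected sets
\[
y\in\Gamma_y^1\subseteq\dots\subseteq\Gamma_y^t=:\Gamma_y\subseteq B(y,R)
\]
such that, for every $l$,
\begin{enumerate}[label=\rm(C\arabic*)]
\item\label{C1} $d(\Gamma_y^l,L_l)\le K$;
\item\label{C2} $d(\Gamma_y^l,L_k)>K$ for all $k>l$; and
\item\label{C3} $d(\Gamma_y\setminus\Gamma_y^l,L_l)>K$.
\end{enumerate}
Then $G[Y]$ has tree-width less than $\theta$.
\end{lemma}

\begin{proof}
Put $R':=2R+5K$ and define
\begin{gather*}
b:=\Delta^{R'+1},\qquad n:=t(1+2\Delta b)^t,\qquad m:=\Delta bn,\\
h_l:=bn+1+t\sum_{k<l}(h_k+b)\quad(1\le l\le t),\qquad \theta:=bn+1+(t^2+tm)(h_t+b).
\end{gather*}
Suppose that $G[Y]$ has tree-width at least $\theta$, and let $\beta$ be a haven of order $\theta$ in $G[Y]$. We will find a $K$-fat model of $K_{t,t}$, which contradicts $G\in\cG$. On one side, its branch sets will be $t$ columns. On the other side, the $l$th branch set will run along $L_l$ and use edges of $G[Y]$ to hop over the columns in its way.

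For $A\subseteq Y$, let $\rk(A)$ be the least size of a set $Z_0\subseteq Y$ with $|Z_0|<\theta$ and $A\cap\beta(Z_0)=\emptyset$. If there is no such set, let $\rk(A):=\theta$. Then $\rk$ is monotone and subadditive, $\rk(A)\le|A|$, and $\rk(Y)=\theta$.

Say that $y\in Y$ \emph{sees} a vertex $q\in L_l$ if $d(q,\Gamma_y)\le K$. By \ref{C3}, this implies $d(q,\Gamma_y^l)\le K$. Let $O_l(y)$ be the set of vertices of $L_l$ seen by $y$, and put $O_l(Z):=\bigcup_{z\in Z}O_l(z)$. By \ref{C1}, the set $O_l(y)$ is non-empty. It lies in $B(y,R+K)$, so $O_l(y)$ and $O_l(Z)$ are disjoint if $d(y,Z)>R'$. For $Q\subseteq L_l$, let $Y(Q)$ be the set of $y\in Y$ that see a vertex of $Q$, and put $w(Q):=\rk(Y(Q))$. We use two facts.
\begin{enumerate}[label=\rm(F\arabic*)]
\item\label{F1} If $Z\ne\emptyset$, then $L_l\setminus O_l(Z)$ has at most $\Delta b|Z|$ components, because each of them has a neighbour in $O_l(Z)$.
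\item\label{F2} If $M\subseteq L_l$ is connected, $w(M)\ge h_l$ and $q\in M$, then there is a connected set $Q$ with $q\in Q\subseteq M$ and $h_l\le w(Q)\le h_l+b$. To find it, grow $Q$ from $q$ one vertex at a time. Only finitely many vertices of $M$ are seen, and each is seen by at most $b$ vertices of $Y$.
\end{enumerate}

\emph{Step 1: the columns.} We choose $z_1,\dots,z_t\in Y$, pairwise at distance more than $R'$, and connected sets $Q_{jl}\subseteq L_l$ for $1\le j,l\le t$, such that
\begin{itemize}
\item $h_l\le w(Q_{jl})\le h_l+b$;
\item $Q_{jl}$ avoids $O_l(\{z_1,\dots,z_t\})$; and
\item some vertex $q_{jl}\in Q_{jl}$ has a neighbour in $O_l(z_j)$.
\end{itemize}
Suppose that $Z=\{z_1,\dots,z_{j-1}\}$ and the sets $Q_{il}$ with $i<j$ have been chosen. For each $l$ and each of the at most $m$ components $M$ of $L_l\setminus O_l(Z)$, define a set $M^*$ as follows. If $w(M)<h_l$, let $M^*:=M$. Otherwise let $M^*\subseteq M$ be a connected set given by \ref{F2}. The union of $Y\cap B(Z,R')$, of all the $Y(Q_{il})$ and of all the $Y(M^*)$ has rank less than $\theta$. Choose $z_j\in Y$ outside this union.

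Fix $l$. The set $O_l(z_j)$ meets some component $M$ of $L_l\setminus O_l(Z)$, but it avoids $M^*$. So $M^*\ne M$, and therefore $w(M^*)\ge h_l$. The component of $M\setminus O_l(z_j)$ that contains $M^*$ has a vertex $q_{jl}$ with a neighbour in $O_l(z_j)$. Applying \ref{F2} to this component and this vertex gives $Q_{jl}$.

\smallskip
\emph{Step 2: the other branch sets.} For $l=t,t-1,\dots,1$, in this order, we construct a connected set $U_l$ containing $Q_{1l},\dots,Q_{tl}$. We maintain a set $Z\subseteq Y$, initially $\{z_1,\dots,z_t\}$. Just before $U_l$ is constructed, we will have $|Z|\le t(1+2\Delta b)^{t-l}$, and $Z$ will avoid $Y(Q_{jk})$ for all $j$ and all $k\le l$. Let
\[
F:=\bigl(Y\cap B(Z,R')\bigr)\cup\bigcup_{j\le t,\ k<l}Y(Q_{jk}).
\]
Then $\rk(F)<h_l$. So there is a set $Z_0$ with $|Z_0|<h_l$ such that the connected set $Y':=\beta(Z_0)$ avoids $F$. As $w(Q_{jl})\ge h_l$, the set $Y'$ meets every $Y(Q_{jl})$.

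Let $\mathcal M$ be the set of components of $L_l\setminus O_l(Z)$ in which some vertex of $Y'$ sees a vertex. Every $Q_{jl}$ lies in a member of $\mathcal M$. Every $y\in Y'$ sees a vertex of a member of $\mathcal M$, since $d(y,Z)>R'$. Join $M,M'\in\mathcal M$ if there are equal or adjacent vertices $y,y'\in Y'$ such that $y$ sees a vertex of $M$ and $y'$ sees a vertex of $M'$. As $Y'$ is connected, so is the resulting graph on $\mathcal M$.

Take a spanning tree of this graph. For each of its edges $MM'$, choose $y,y'$ as above and form a \emph{link}. It consists of $\Gamma_y^l$ and $\Gamma_{y'}^l$, together with two \emph{spurs}: paths of length at most $K$ from $\Gamma_y^l$ to $M$ and from $\Gamma_{y'}^l$ to $M'$. Let $U_l$ be the union of the members of $\mathcal M$ and of these links. It is connected. Finally, add all the chosen vertices $y,y'$ to $Z$. By \ref{F1} there are at most $2\Delta b|Z|$ of them, and they avoid $F$. So the conditions on $Z$ are maintained.

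\smallskip
\emph{Step 3: fatness.} The links of $U_l$ lie within distance $R+K$ of the vertices chosen for $U_l$, and its spurs lie within distance $K$ of $L_l$. Vertices chosen for different sets $U_l$ are more than $R'$ apart, and they are more than $R'$ from every $z_j$.

Let $k>l$, so that $U_k$ was constructed before $U_l$. The set $U_l\cap L_l$ lies at distance at least $4K$ from $L_k$ and from the spurs of $U_k$. The members of $\mathcal M$ used for $U_l$ avoid $O_l(Z)$, so they lie at distance more than $K$ from the columns used in $U_k$ and from every $\Gamma_{z_j}$. The links of $U_l$ lie at distance more than $K$ from $L_k$, by \ref{C2} and because $d(L_l,L_k)\ge5K$. They lie at distance at least $3K$ from the links of $U_k$ and from every $\Gamma_{z_j}$. Hence the $2t$ connected sets $U_1,\dots,U_t,\Gamma_{z_1},\dots,\Gamma_{z_t}$ are pairwise at distance more than $K$.

Let $E_{jl}$ be a shortest path from $q_{jl}$ to $\Gamma_{z_j}$. It has length $K+1$, so it has no inner vertex in $U_l\cup\Gamma_{z_j}$, and it lies in $B(L_l,2K)\cap B(z_j,R+2K)$. It follows that these paths are pairwise at distance at least $K$, and that $E_{jl}$ is at distance at least $K$ from every $U_k$ with $k\ne l$ and every $\Gamma_{z_i}$ with $i\ne j$. We have found a $K$-fat model of $K_{t,t}$.
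\end{proof}

Next we dispense with the order in which the columns pass the sets. What makes this possible is that the columns have size linear in the number of sets.

\begin{lemma}\label{lem:stack2}
Let $c\ge1$ be an integer and let $N:=2(4c)^t$. Consider all pairs $(X,C)$, in graphs $G\in\cG$, for which there are connected sets $L_1,\dots,L_N$ such that
\begin{itemize}
\item $C,L_1,\dots,L_N$ are pairwise at distance at least $5K$; and
\item every $x\in X$ lies in a connected set of at most $cN$ vertices that meets all of $L_1,\dots,L_N$.
\end{itemize}
This family of pairs has dimension at most $1$.
\end{lemma}

\begin{proof}
Fix $x\in X$. List the vertices of its connected set in a sequence that starts with $x$ and all of whose prefixes are connected. Give a vertex the \emph{letter} $a$ if it lies within distance $K$ of $L_a$. Each vertex has at most one letter, and every letter occurs. So the set $A_0$ of letters occurring at most $2c$ times has size at least $(4c)^t$.

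We select letters $a_1,\dots,a_t$, shortening the sequence as we go. Given $A_{l-1}$, let $a_l$ be its letter that occurs first. The occurrences of $a_l$ cut the rest of the current sequence into at most $2c$ intervals. One of these contains the first occurrences of at least $(|A_{l-1}|-1)/2c\ge|A_{l-1}|/4c$ other letters of $A_{l-1}$. Let $A_l$ be the set of these letters, and delete everything after this interval.

In the final sequence, each of $a_1,\dots,a_t$ occurs, and all occurrences of $a_l$ precede all occurrences of $a_{l+1}$. Let $\Gamma_x^t$ be the final sequence. For $l<t$, let $\Gamma_x^l$ be its part before the first occurrence of $a_{l+1}$. These sets satisfy \ref{C1}--\ref{C3} for $L_{a_1},\dots,L_{a_t}$.

There are at most $N^t$ possibilities for $(a_1,\dots,a_t)$. By Lemma~\ref{lem:basic}, we may therefore assume that this tuple is the same for all $x\in X$. Given $r$, put $Y:=B_C(X,r)$. For $y\in Y$, choose a path of length at most $r$ in $G[C]$ from $y$ to some $x\in X$, and let $\Gamma_y^l$ be its union with $\Gamma_x^l$. As $C$ is far from every $L_a$, conditions \ref{C1}--\ref{C3} still hold. By Lemma~\ref{lem:stack} with $R:=r+cN$, the finite subgraphs of $G[Y]$ have bounded tree-width.

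By Theorem~\ref{thm:tw} and the degree bound, $G[Y]$ has a $2$-colouring whose monochromatic $r$-near-components have bounded size. A path of length at most $r$ in $G[C]$ between two vertices of $X$ lies in $Y$. So this colouring restricts to the required colouring of $X$ in $C$.
\end{proof}

\section{Proof of Lemma~\ref{lem:bdry}}

For every state $\sigma$, fix at most $tp$ paths as in \ref{D3} whose union is the union of the sets in the list of $\sigma$. We call them the \emph{paths of $\sigma$}. For each of them fix an ancestor of $\sigma$, its \emph{home}, of whose domain it is a geodesic. By \ref{D1}, every path of $\sigma$ has distance more than $\rho_t\ge5K$ from $C_\sigma$, and every vertex of $\partial C_\sigma$ lies within distance $\rho_1+1$ of a path of $\sigma$.

Put $c:=\rho_1+2$ and $N:=2(4c)^t$. Fix a state $\sigma_0$ and a vertex $x_0\in\partial C_{\sigma_0}$. For $a=1,\dots,N$, given $x_{a-1}\in\partial C_{\sigma_{a-1}}$, we proceed as follows. Choose a path $\pi_a$ of length at most $\rho_1+1$ from $x_{a-1}$ to a path $P_a$ of $\sigma_{a-1}$, and let $\sigma_a$ be the home of $P_a$. Then $x_{a-1}\in C_{\sigma_{a-1}}\subseteq C_{\sigma_a}$. If $\pi_a\subseteq C_{\sigma_a}$, we stop. Otherwise let $x_a\in\partial C_{\sigma_a}$ be the last vertex of $\pi_a$ before it first leaves $C_{\sigma_a}$.

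Partition $\partial C_{\sigma_0}$ according to the sequence $P_1,P_2,\dots$ obtained in this way, and according to whether the process stopped. There are at most $tp$ choices in each step, so the number of classes is bounded. By Lemma~\ref{lem:basic}, it suffices to show that the classes $X$ give a family of pairs $(X,C_{\sigma_0})$ of dimension at most $1$.

Suppose that the process stopped in step $a$. Following $\pi_1,\pi_2,\dots,\pi_a$ through $x_1,\dots,x_{a-1}$ gives a walk of length at most $cN$ from $x_0$ to $P_a$ inside $C_{\sigma_a}$. As $P_a$ is a geodesic of $C_{\sigma_a}$, Lemma~\ref{lem:basic}(iii) applies to $X$.

Suppose that the process did not stop. Then $\pi_1\cup\dots\cup\pi_N$ is a connected set of at most $cN$ vertices that contains $x_0$ and meets $P_1,\dots,P_N$. For each $a$, the domain $C_{\sigma_{a-1}}$ contains $C_{\sigma_0}$ and $P_1,\dots,P_{a-1}$, and it has distance more than $5K$ from $P_a$. So Lemma~\ref{lem:stack2} applies to $X$, with $L_a:=P_a$. \qed

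\section{Proof of Lemma~\ref{lem:glue}}

The lemma is modelled on the partition theorem of Dranishnikov \cite{Dr} and on the extension of colourings along tree-decompositions in \cite{BBEGLPS}. We give a direct proof, because our hypotheses concern the metrics $d_{C_s}$, which vary with $s$. All bounds below are uniform over the given family of nested systems.

Write $C:=C_o$ and $X:=\bigcup_sW_s$. Let $X_s^h$ be the union of the sets $W_{s'}$ over the descendants $s'$ of $s$ that lie at most $h$ levels below $s$.

\medskip
\emph{Step 1: for each fixed $h$, the pairs $(X_s^h,C_s)$ have dimension at most $2$.} For $h=0$ this is a hypothesis. Let $h\ge1$, and fix $r$. For each descendant $s'$ exactly $h$ levels below $s$, let $W_{s'}^\circ$ be the set of $v\in W_{s'}$ with $d_{C_s}(v,C_s\setminus C_{s'})>r$. A path of length at most $r$ in $G[C_s]$ that starts in $W_{s'}^\circ$ stays in $C_{s'}$. So $(r,a)$-colourings of the sets $W_{s'}$ in $C_{s'}$ combine to an $(r,a)$-colouring of $\bigcup_{s'}W_{s'}^\circ$ in $C_s$. By \ref{N2}, the rest of $X_s^h$ lies in $B_{C_s}(X_s^{h-1},r)$. The induction hypothesis and Lemma~\ref{lem:basic}(i) and (ii) complete the step.

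\medskip
\emph{Step 2: the partition.} Fix $r\ge1$. We construct a partition of $X$ as in Lemma~\ref{lem:mult}.

For $v\in C$, let $g(v)$ be the largest depth of a node $s$ with $v\in C_s$. By \ref{N1} and \ref{N2}, the values of $g$ on adjacent vertices differ by at most $1$. For $s\ne o$, put $e_s(v):=d_C(v,C\setminus C_s)$. A path in $G[C]$ can leave $C_s$ only through a vertex on which $g$ equals $\dep(s)-1$. Hence
\begin{equation}\label{eq:depth}
e_s(v)>g(v)-\dep(s)\qquad\text{for all }v\in C_s.
\end{equation}

Put $h:=9r$, and call a node \emph{selected} if its depth is divisible by $h$. For a selected node $s\ne o$, define the \emph{collar}
\[
A_s:=\{v\in X: 2r<e_s(v)\le9r\}.
\]
By \eqref{eq:depth}, the collars are pairwise disjoint and $A_s\subseteq X_s^h$. As $A_s\subseteq B_{C_s}(\partial C_s,9r)$, it has a $(2r,a)$-colouring in $C_s$ with the colours red and blue, for a bounded $a$. Call the monochromatic $2r$-near-components \emph{cells}, and fix a representative vertex in each cell. For $v\in X$, let $\hat v$ be the representative of the cell containing $v$, or $v$ itself if $v$ lies in no collar. For $v\in A_s$ we have $d_{C_s}(v,\hat v)\le2ra$.

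Say that $v\in X$ has \emph{passed} a selected node $s\ne o$ if either $e_s(v)>7r$, or $e_s(v)>4r$ and $v$ is a red vertex of $A_s$. Every vertex has passed $o$. Let $s(v)$ be the deepest selected node that $v$ has passed. By \eqref{eq:depth}, the following hold.
\begin{itemize}
\item If $v\in A_s$, then $s(v)$ is either $s$ or the ancestor $h$ levels above $s$, according to whether or not $v$ has passed $s$.
\item For every $v\in X$, both $v$ and $\hat v$ lie in $X_{s(v)}^{2h}$, and their distance in $C_{s(v)}$ is at most $2ra$.
\end{itemize}

By Step~1 and Lemma~\ref{lem:mult}, for each selected $s$ there is a partition $\Pi_s$ of $X_s^{2h}$ into parts of bounded size such that every ball of radius $r+2ra$ in $G[C_s]$ meets at most three parts. \emph{Label} each $v\in X$ by the node $s(v)$ together with the part of $\Pi_{s(v)}$ that contains $\hat v$. Each label is used on boundedly many vertices.

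\medskip
\emph{Step 3: every ball $B$ of radius $r$ in $G[C]$ contains at most three labels.} Suppose first that $s(v)$ is the same node $s$ for all $v\in B\cap X$, and that this set is non-empty. Then $B\subseteq C_s$, since either $s=o$ or $e_s>4r$ somewhere on $B$. So the vertices $\hat v$ with $v\in B\cap X$ lie in a ball of radius $r+2ra$ in $G[C_s]$, and they meet at most three parts of $\Pi_s$.

Otherwise, some selected node $s$ has been passed by one vertex of $B\cap X$ but not by another. At these vertices we have $e_s>4r$ and $e_s\le7r$, respectively. The values of $e_s$ on $B$ differ by at most $2r$, so $2r<e_s\le9r$ throughout $B$. Thus $B\subseteq C_s$ and $B\cap X\subseteq A_s$, and $B$ meets at most one red cell and at most one blue cell.

The label of a vertex of $A_s$ is determined by its cell and by whether it has passed $s$. In a red cell this changes at $e_s=4r$, and in a blue cell at $e_s=7r$. These thresholds are $3r$ apart, so at most one of the two cells carries two labels in $B$. Again there are at most three labels. By Lemma~\ref{lem:mult}, this completes the proof. \qed

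\section{Consequences, and graphs of unbounded degree}\label{sec:end}

\begin{proof}[Proof of Corollary~\ref{cor:geo}]
Let $G$ be a graph of bounded degree that is quasi-isometric to $M$. For a complete Riemannian manifold with Ricci curvature bounded below, such a graph is provided by Kanai \cite{Ka}. Quasi-isometries preserve asymptotic dimension \cite{BD} and asymptotic minors \cite[Observation~2.4]{GP}. If a finite graph $J$ is not an asymptotic minor of $M$, then $G$ has no $K$-fat $J$ minor for some $K$. By Theorem~\ref{thm:main}, the asymptotic dimension of $G$, and hence of $M$, is at most $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:col}]
Apply Theorem~\ref{thm:main} with $r=1$. In a graph of bounded degree, a set of bounded diameter has bounded size.
\end{proof}

We close with a remark on Question~\ref{q}. The proof of Lemma~\ref{lem:dec} uses the degree bound only to know that $G$ is countable. The essential use of the bound is in Lemma~\ref{lem:stack}, where it enters twice. It ensures that deleting a ball splits a set $L_l$ into boundedly many components, and that a haven against few vertices is also a haven against few balls. A version of Lemma~\ref{lem:stack2} that is uniform in $\Delta$, with bounded diameter in place of bounded size, therefore seems to be the main missing ingredient.

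\end{document}
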